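# Smectic order in random packings of $1\times2\times k$ bricks on the cubic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random packings of upright $1\times2\times k$ bricks in $\mathbb Z^3$, $k\ge2$, at fugacity $\lambda$. Excluded volume is the only interaction. We show that for all large $\lambda$ the packing is smectic: the bricks gather into horizontal layers of height $k$, and each layer remains liquid. There are exactly $k$ extremal periodic Gibbs measures. Each has vertical period $k$, is invariant under all horizontal lattice symmetries, and has exponentially decaying correlations. To our knowledge this is the first proof of a smectic phase in a hard-core model.

We also treat hard $2\times2\times1$ plates with all three orientations allowed. When one orientation is sufficiently disfavored, we establish the spontaneous layering found numerically by Rakala, Mandal, Biswas, Damle, Dhar and Rajesh, both at high fugacity and at full packing.

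## 1 Introduction

This paper concerns a gas of hard bricks standing upright on the cubic lattice. We show that it has *smectic order* at high fugacity, and we determine all of its periodic Gibbs measures.

### 1.1 The model

Fix an integer $k\ge2$. The elements $(u,z)$ of $\mathbb Z^2\times\mathbb Z$ are called **cells**, and $\{u\}\times\mathbb Z$ is a **column**. For a nearest-neighbor edge $e=\{u,u'\}$ of $\mathbb Z^2$ and $z\in\mathbb Z$, the **brick** with **base** $e$ and **bottom** $z$ is
$$B_{e,z}:=e\times\{z,z+1,\dots,z+k-1\}.$$
Its **offset** is $z \bmod k$. A **configuration** $\sigma$ is a set of pairwise disjoint bricks. A cell covered by no brick of $\sigma$ is **vacant**.

Let $\lambda>0$. A probability measure on configurations is a **Gibbs measure** at fugacity $\lambda$ if the following holds for every finite set $\Lambda$ of cells. Given the bricks not contained in $\Lambda$, each admissible choice of the bricks contained in $\Lambda$ has probability proportional to $\lambda^{\text{number of bricks}}$.

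A Gibbs measure is **periodic** if it is invariant under a finite-index subgroup of $\mathbb Z^3$, and **extremal** if it is trivial on tail events. Distances are in the $\ell^\infty$ norm, and $C,c>0$ denote constants depending only on $k$.

### 1.2 Discussion and results

In a smectic liquid crystal the molecules form a periodic stack of layers, with no positional order inside a layer. Simulations have indicated since the 1980s that excluded volume alone can produce such a phase, first for rods held parallel to a fixed axis [SLF] and then for freely rotating rods [FLS]. Nematic and columnar order have since been proved for hard-core models (see Section 1.3), but we know of no such proof for smectic order. Our model is a lattice counterpart of the parallel rods of [SLF]. In particular, the vertical axis is prescribed, and it is the layering that is spontaneous.

High density does not by itself force layers. Partition $\mathbb Z^2$ into regions that can be tiled by dominoes, and give each region an offset. Above each region, stack slabs of height $k$ with that offset, filling each slab according to any domino tiling. The result has no vacancies, and it need not be layered at all. Any layering must therefore be selected by entropy.

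At low fugacity the Gibbs measure is unique, by Dobrushin's criterion [G]. Our first theorem describes the high-fugacity regime.

**Theorem 1.1.** *For each $k\ge2$ there is $\lambda_0$ such that for every $\lambda>\lambda_0$ there is a Gibbs measure $\mu_0$ with the following properties.*

1. *Invariance and extremality: $\mu_0$ is extremal. It is invariant under translations by $\mathbb Z^2\times k\mathbb Z$ and under the rotations and reflections of $\mathbb Z^2$, acting on the horizontal coordinates.*
2. *Layering: for every edge $e$,*
$$\tfrac14-C\lambda^{-1/2}\le\mu_0(B_{e,z}\in\sigma)\le\tfrac14\quad\text{if }k\mid z,\qquad \mu_0(B_{e,z}\in\sigma)\le\frac{(\log\lambda)^C}{\lambda}\quad\text{if }k\nmid z. \tag{1.1}$$
3. *Decay of correlations: let $f,g$ take values in $[-1,1]$. Suppose that $f$ is determined by the bricks meeting a finite set $A$, and $g$ by the bricks meeting a set $A'$. Then*
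$$|\mathrm{Cov}_{\mu_0}(f,g)|\le C|A|\exp\Big(-\frac{c\,\mathrm{dist}(A,A')}{\sqrt\lambda\,\log^3\lambda}\Big). \tag{1.2}$$

Thus $\mu_0$ breaks translation symmetry along exactly one axis. Let $\mu_i$ be its translate by $i$ units upwards. By (1.1), the measures $\mu_0,\dots,\mu_{k-1}$ are distinct. The second theorem rules out any further periodic phase, such as a crystalline or columnar one.

**Theorem 1.2.** *For $\lambda>\lambda_0$, every periodic Gibbs measure is a convex combination of $\mu_0,\dots,\mu_{k-1}$.*

When $k=2$ the bricks are two of the three orientations of a $2\times2\times1$ plate. In the **hard-plate model** we also admit the third, horizontal, orientation. We call such plates **flats** and give them fugacity $s\lambda$. The value $\lambda=\infty$ stands for the fully packed model, in which vacancies are forbidden and each flat has weight $s$. Simulations of the fully packed model show a layered phase for small $s$ [R+].

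**Theorem 1.3.** *There are $s_0,\lambda_0>0$ such that the hard-plate model satisfies the following.*

1. *If $0\le s\le s_0$ and $\lambda_0<\lambda\le\infty$, there is a Gibbs measure in which each cell is covered by a brick of offset $0$ with probability at least $9/10$. In particular, vertical translation symmetry is broken.*
2. *If $\lambda_0<\lambda<\infty$ and $0\le s\le\lambda^{-1/3}$, then Theorems 1.1 and 1.2 hold, with the last bound in (1.1) replaced by $(\log\lambda)^C\lambda^{-2/3}$.*

### 1.3 Background and related works

#### 1.3.1 Liquid crystals

Onsager [O] predicted nematic order for long hard rods. For hard-core models with finitely many orientations, nematic order was proved by Ioffe–Velenik–Zahradník [IVZ], Disertori–Giuliani [DG] and Disertori–Giuliani–Jauslin [DGJ]; see also He [H1]. For dimers with attractive interactions see Heilmann–Lieb [HL2], Jauslin–Lieb [JL] and He [H2]. Hadas–Peled [HP] proved columnar order for hard $2\times2$ squares and classified the periodic Gibbs measures of that model.

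#### 1.3.2 Plates on the cubic lattice

Rakala et al. [R+] mapped the phase diagram of fully packed plates numerically, and report power-law correlations within the layers of the layered phase. Mandal et al. [M+] simulated the case $s=1$ with vacancies. They found a layered phase at intermediate densities, again with apparent power-law correlations. Item 2 of Theorem 1.3 gives a different range of parameters, in which the layered phase has exponential decay.

The closest rigorous result for these particles is due to He [H3], who added a side-to-side attraction between plates. The ground states of that model are layered, but the low-temperature phase is columnar.

#### 1.3.3 The monomer-dimer model

A single perfect layer of bricks is a monomer-dimer model on $\mathbb Z^2$. By the theorem of Heilmann–Lieb [HL1] that model has no phase transition, and van den Berg [B] gave a proof by disagreement paths. Bayati et al. [BGKNT] showed that its correlations decay at a rate of order at least $\lambda^{-1/2}$ on any graph of bounded degree.

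In our model the layers interact through bricks of the wrong offset. As $\lambda\to\infty$ this interaction weakens, but the layers approach the critical dimer model. The two effects have to be compared quantitatively.

### 1.4 Proof overview

**Layering:** Along a column, the offset can change only at a vacancy. If two adjacent columns have different offsets over a long range of heights, then no brick joins them there, and this costs dimer entropy. We prove that vacancies and such long seams are rare. For $k\ge3$ reflection positivity is available only in vertical planes, so in the third direction we use supermultiplicativity of slab partition functions. A Peierls argument then singles out one offset.

**Small clusters:** Suppose the preferred offset is $0$. The other bricks form finite clusters. Lowering a cluster into the layers always makes room for one more brick. Consequently the probability of a small cluster at a given place is at most $\lambda^{-1}$, up to logarithms, *in every domain*. The recursion for the monomer-dimer model contracts by a factor $1-c\lambda^{-1/2}$ every two steps, and so it tolerates a perturbation of this size.

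**Large clusters:** These obey no such uniform bound, since they can be likely in a thin vertical tube. They are, however, very rare under any periodic Gibbs measure. We construct a coupling of two Gibbs measures which needs only this unconditional estimate.

From [HP] we use the notion of a rare set and the argument that carries chessboard bounds over to all periodic Gibbs measures (Lemmas 2.1 and 3.4). That paper also combines such bounds with disagreement percolation to classify Gibbs measures. The two-step contraction in Section 6 adapts that of [BGKNT], and the coupling in Section 7 is a block version of that of van den Berg–Maes [BM].

### 1.5 Reader's guide

Part I shows that every periodic Gibbs measure is layered. Part II shows that the offset determines the measure. Theorems 1.1 and 1.2 are proved in Section 7, and Theorem 1.3 in Section 8. Part III lists open questions.

# Part I. Existence of layered Gibbs measures

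## 2 Preliminaries

Until Section 8, $\lambda$ is assumed sufficiently large in terms of $k$. Set
$$v:=\lambda^{-1/(2k)},\qquad m:=\lceil100\log\lambda\rceil,\qquad M:=km .$$

A random subset $U$ of a countable set is **$\varepsilon$-rare** if $\mathbb P(A\subset U)\le\varepsilon^{|A|}$ for all finite $A$.

**Lemma 2.1.** *For $\varepsilon\le1$, a union of $n$ sets, each $\varepsilon$-rare, is $n\varepsilon^{1/n}$-rare. No independence is needed.*

*Proof.* There are $n^{|A|}$ ways to assign the points of $A$ to the $n$ sets. In each of them, some set receives at least $|A|/n$ points. ∎

In $\mathbb Z^3$, "connected" refers to nearest neighbors and "$*$-connected" to points at $\ell^\infty$ distance one. For finite $S\subset\mathbb Z^3$, let $\widehat S$ be the union of $S$ and the finite components of its complement. If $S$ is $*$-connected, then $\operatorname{diam}\widehat S=\operatorname{diam}S<|S|$.

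**Lemma 2.2 (Peierls argument).** *Let $U\subset\mathbb Z^3$ be $\varepsilon$-rare, with $\varepsilon\le1/600$.*

1. *Almost surely, $\mathbb Z^3\setminus U$ has a unique infinite component $I(U)$, and every $*$-component of $\mathbb Z^3\setminus I(U)$ equals $\widehat S$ for a finite $*$-component $S$ of $U$.*
2. *For $x\in\mathbb Z^3$ and $n\ge1$, the probability that $x\in\widehat S$ for a $*$-component $S$ of $U$ with $|S|\ge n$ is at most $(300\varepsilon)^n$.*

*Proof.* A given point lies in at most $(26e)^t$ $*$-connected sets of size $t$. Hence all $*$-components of $U$ are almost surely finite. If $x\in\widehat S$ and $|S|=t$, then $S$ meets both rays from $x$ parallel to the first axis, so it contains one of $t$ specified points. Item 2 follows from $\sum_{t\ge n}t(26e\varepsilon)^t\le(300\varepsilon)^n$. In particular, almost surely every $\widehat S$ lies in a maximal one.

For item 1 we use the following fact [T]: if $S$ is finite and $*$-connected, then the set $\partial S$ of points outside $\widehat S$ that are $*$-adjacent to $S$ is connected. Every point outside $\widehat S$ that is $*$-adjacent to $\widehat S$ belongs to $\partial S$. When $S$ is a $*$-component of $U$, the set $\partial S$ misses $U$. It follows that any two of the sets $\widehat S$ are nested or at distance at least $2$.

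A path between two points outside all the $\widehat S$ can be rerouted along $\partial S$ around each maximal $\widehat S$ that it enters. So the complement of $\bigcup\widehat S$ is connected. It is infinite, because finite sets at mutual distance at least $2$ cannot cover a cofinite set. Every other component of $\mathbb Z^3\setminus U$ lies in some $\widehat S$. ∎

## 3 Vacancies and long seams are rare

Let $H_j:=\{jM,\dots,(j+1)M-1\}$. For an edge $e$ and $j\in\mathbb Z$, the pair $(e,j)$ is a **seam** of $\sigma$ if no brick of $\sigma$ with base $e$ meets $e\times H_j$. The goal of this section is the following estimate.

**Proposition 3.1.** *Under every periodic Gibbs measure:*

1. *The set of vacant cells is $v$-rare.*
2. *For each horizontal axis, the set of seams $(e,j)$ with $e$ parallel to that axis is $\lambda^{-1}$-rare.*

### 3.1 The chessboard estimate

Let $L$ be large and even, and let $\mathbb T:=(\mathbb Z/L\mathbb Z)^2$. Give a packing of $\mathbb T\times\{0,\dots,h-1\}$ the weight $v^{\text{number of vacant cells}}$. This is proportional to $\lambda^{\text{number of bricks}}$. Let $Z(h)$ be the total weight, with $Z(0)=1$, and let $\mathbb P_L$ be the associated probability measure for $h=L$. Then
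$$Z(h)Z(h')\le Z(h+h'),\qquad Z(h)\ge v^{kL^2}. \tag{3.1}$$
The first inequality comes from stacking two packings. The second comes from using $\lfloor h/k\rfloor$ full layers.

Consider the reflections of $\mathbb T$ in the axis-parallel lines that run halfway between vertices. They generate a group $\mathcal G$ acting simply transitively on $\mathbb T$. Call an event **$u$-local** if it is determined by the bricks meeting the column of $u$. For such an event $E$, put $E^*:=\bigcap_{\tau\in\mathcal G}\tau E$.

**Lemma 3.2.** *If $E_u$ is $u$-local for each $u\in\mathbb T$, then*
$$\mathbb P_L\Big(\bigcap_uE_u\Big)\le\prod_u\mathbb P_L(E_u^*)^{1/L^2}.$$

*Proof.* Attach to each edge $e$ of $\mathbb T$ the set of bottoms of the bricks with base $e$. The weight, including the disjointness constraint, is a product over $u$ of one fixed symmetric function of the four variables at $u$. Fix a reflection and condition on the variables of the edges that it bisects. The two halves of the torus are then independent, and their laws are mirror images. Hence $\mathbb P_L$ is reflection positive, and the claim is the resulting chessboard estimate; see [FILS] or [FV, Theorem 10.11 and Remark 10.15]. ∎

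### 3.2 Finite volume

**Lemma 3.3.** *For all large even $L$:*

1. *For every set $A$ of cells, $\mathbb P_L(\text{all cells of }A\text{ are vacant})\le v^{|A|-kL^2}$.*
2. *Let $A$ be a set of pairs $(e,j)$ with all edges $e$ parallel and $H_j\subset\{0,\dots,L-1\}$. Then $\mathbb P_L(\text{all pairs in }A\text{ are seams})\le\lambda^{-|A|}$.*

*Proof of item 1.* Let $E_u$ be the event that the $n_u$ cells of $A$ in column $u$ are vacant. On $E_u^*$, the $n_u$ horizontal planes through these cells are entirely vacant. They split the system into slabs of total height $L-n_u$. By (3.1),
$$\mathbb P_L(E_u^*)\le\frac{v^{n_uL^2}Z(L-n_u)}{Z(L)}\le\frac{v^{n_uL^2}}{Z(n_u)}\le v^{(n_u-k)L^2}.$$
Now apply Lemma 3.2. ∎

*Proof of item 2.* Suppose the edges point east, and assign each to its western endpoint. Let $E_u$ be the event that the pairs of $A$ assigned to $u$ are seams. Let $J$ be the set of their indices $j$, and let $n=|J|$. By Lemma 3.2 it suffices to prove that $\mathbb P_L(E_u^*)\le\lambda^{-nL^2}$.

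Deleting the $\mathcal G$-orbit of an edge splits $\mathbb T$ into $L/2$ cyclic ladders, each of width $2$ and length $L$. On $E_u^*$, every brick meeting the heights $H_j$, $j\in J$, has its base within a ladder. Let $Z^{\rm lad}$ be the weight of the packings of $\mathbb T\times H_0$ that use only such bases.

*Cutting.* Given a packing in $E_u^*$, delete the bricks that cross the top or bottom plane of some $H_j$, $j\in J$. There are at most $2n$ such planes. So at most $nL^2$ bricks are deleted, and each deletion divides the weight by $\lambda$. The deleted set is specified by one of at most $4k$ choices for each plane and column. By (3.1), the weight of $E_u^*$ is therefore at most $(16k^2\lambda)^{nL^2}(Z^{\rm lad})^nZ(L-nM)$. Also $Z(L)\ge Z(M)^nZ(L-nM)$. Thus
$$\mathbb P_L(E_u^*)\le\Big((16k^2\lambda)^{L^2}\,\frac{Z^{\rm lad}}{Z(M)}\Big)^n. \tag{3.2}$$

*The denominator.* The $L\times L$ square has $e^{(G/\pi+o(1))L^2}$ domino tilings, where $G$ is Catalan's constant and $G/\pi=0.2915\ldots$ [K, TF]. Using $m$ full layers gives
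$$Z(M)\ge e^{0.29mL^2}. \tag{3.3}$$

*The numerator.* Let $\varphi=(1+\sqrt5)/2$. A set of $2r$ vertices of the ladder $\{0,1\}\times\mathbb Z$ has at most $\varphi^r$ perfect matchings. To see this, consider the first rung that meets the set. If it contains one vertex of the set, the partner of that vertex is forced. If it contains two, they are matched either to each other or both to the next rung. The claim follows by induction, as $\varphi^{r-1}+\varphi^{r-2}=\varphi^r$.

A cyclic ladder is opened by fixing the states of two edges. Hence a set $Y\subset\mathbb T$ has at most
$$2^L\varphi^{|Y|/2} \tag{3.4}$$
perfect matchings within the ladders.

Now fix the vacant cells of a packing of $\mathbb T\times H_0$. Each maximal vertical run of covered cells is cut into pieces of length $k$ in only one way. This determines, for each $z$, the set $Y_z$ of columns in which a piece begins at height $z$. We have $\sum_z|Y_z|\le mL^2$, and the packing amounts to a perfect matching of each $Y_z$. Since $\frac12\log\varphi<0.241$, for large $\lambda$ and $L$,
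$$Z^{\rm lad}\le(1+v)^{ML^2}\,2^{LM}\,\varphi^{mL^2/2}\le e^{0.25mL^2}. \tag{3.5}$$

Finally, $16k^2\lambda e^{-0.04m}\le16k^2\lambda^{-3}\le\lambda^{-1}$. The required bound follows from (3.2), (3.3) and (3.5). ∎

### 3.3 Infinite volume

The next lemma is a form of the argument in [HP, Section 3.2]. Let $\Lambda_L:=\{0,\dots,L-1\}^3$.

**Lemma 3.4.** *Let $\mu$ be a Gibbs measure invariant under a finite-index subgroup $\mathcal L\subset\mathbb Z^3$. Let $E$ be an event determined by the bricks contained in a finite box $\Delta$, and let $X_L:=\{x\in\mathcal L:\Delta+x\subset\Lambda_L\}$. Suppose there are $a,\delta>0$ such that for all large even $L$ and all $X\subset X_L$,*
$$\mathbb P_L\Big(\bigcap_{x\in X}(E+x)\Big)\le e^{aL^2}\delta^{|X|}.$$
*Then $\mu(E)\le\delta$.*

*Proof.* Write $\sigma_L$ for the set of bricks contained in $\Lambda_L$. Let $Z^-$ be the sum of $\lambda^{|\omega|}$ over the packings $\omega$ of the cells at distance more than $k$ from the complement of $\Lambda_L$. For every packing $\omega$ of $\Lambda_L$, the Gibbs property gives $\mu(\sigma_L=\omega)\le\lambda^{|\omega|}/Z^-$.

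The system defining $\mathbb P_L$ has at most $CL^2$ more possible bricks than the one defining $Z^-$. So $\mathbb P_L(\sigma_L=\omega)\ge(1+\lambda)^{-CL^2}\lambda^{|\omega|}/Z^-$. It follows that $\mu(\Phi)\le(1+\lambda)^{CL^2}\mathbb P_L(\Phi)$ for every nonnegative function $\Phi$ of $\sigma_L$.

Take $\Phi=\prod_{x\in X_L}(1+t\mathbf 1_{E+x})$, with $t>0$. Expanding the product gives $\mathbb P_L(\Phi)\le e^{aL^2}(1+t\delta)^{|X_L|}$. Jensen's inequality gives $\log\mu(\Phi)\ge|X_L|\,\mu(E)\log(1+t)$. Since $|X_L|$ has order $L^3$, letting $L\to\infty$ yields
$$\mu(E)\log(1+t)\le\log(1+t\delta).$$
Divide by $t$ and let $t\to0$. ∎

*Proof of Proposition 3.1.* Let $A$ be a finite set of cells, or of pairs with parallel edges. Choose a finite-index subgroup $\mathcal L\subset\mathbb Z^2\times M\mathbb Z$ that preserves $\mu$ and for which the translates of $A$ are disjoint. Lemma 3.3, applied to unions of these translates, gives the hypothesis of Lemma 3.4 with $\delta=v^{|A|}$ or $\delta=\lambda^{-|A|}$, respectively. ∎

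## 4 The $k$ phases

Say that $\sigma$ has **phase** $i\in\mathbb Z/k\mathbb Z$ if the cells not covered by bricks of offset $i$ form only finite connected components. This is a tail event, since changing a set in finitely many cells neither creates nor destroys the existence of an infinite component. It is invariant under the symmetries listed in item 1 of Theorem 1.1. A measure has phase $i$ if almost every configuration does.

A **segment** is a set $\{u\}\times H_j$, identified with $(u,j)\in\mathbb Z^3$. It is **bad** if it contains a vacant cell, or if $(e,j)$ is a seam for the edge $e$ leading east or north from $u$. Otherwise it is **good**.

**Proposition 4.1.** *Under every periodic Gibbs measure, the set of bad segments is $\lambda^{-1/(7k)}$-rare. Almost surely, all bricks meeting the infinite component of good segments have the same offset $i$, and $i$ is the unique phase of $\sigma$.*

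*Proof.* By Proposition 3.1 and a union bound, the segments containing a vacant cell are $Mv$-rare. By Proposition 3.1 and Lemma 2.1, the bad segments are then $3(Mv)^{1/3}$-rare, and $3(Mv)^{1/3}\le\lambda^{-1/(7k)}$.

Two bricks that follow each other in a column without a gap have the same offset. So the bricks meeting a good segment share an offset, and vertically adjacent good segments agree. Horizontally adjacent good segments also agree: there is no seam between them, so some brick meets both.

By Lemma 2.2 the good segments have a unique infinite component $I$, which therefore has a single offset $i$. The components of the complement of $I$ are finite, so $\sigma$ has phase $i$. The cells of $I$ form an infinite connected set covered only by bricks of offset $i$, which excludes every other phase. ∎

**Corollary 4.2.** *For each $i$ there is a periodic Gibbs measure of phase $i$. Every periodic Gibbs measure is a convex combination of such measures.*

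*Proof.* Conditioning a Gibbs measure on a tail event gives a Gibbs measure [G, Theorem 7.7], and conditioning on a phase preserves periodicity. This proves the second claim. A periodic Gibbs measure exists, as a limit point of averages of translates of any Gibbs measure. Conditioning it on a phase of positive probability and translating vertically proves the first. ∎

# Part II. Characterization of the periodic Gibbs measures

## 5 Dimers and clusters

We now describe configurations of phase $0$ as perturbations of a stack of monomer-dimer configurations. Set
$$N:=280k,\qquad D:=Nm,\qquad R:=m\lceil\sqrt\lambda\log^2\lambda\rceil .$$

### 5.1 Definitions

**Sites and blocks:** A **site** is a set of cells $\{u\}\times\{jk,\dots,jk+k-1\}$, identified with $(u,j)\in\mathbb Z^3$. Distances between sites refer to these coordinates. A **block** is a cube of sites $Rx+\{0,\dots,R-1\}^3$, identified with $x\in\mathbb Z^3$, and distances between blocks refer to $x$. Every block is a union of segments. For a block $Q$, let $Q^+$ be the union of the $27$ blocks at distance at most one from it.

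**Polymers:** The **support** of a set of bricks is the set of sites that it meets. A brick of offset $0$ fills two sites and is called a **dimer**. Any other brick meets four sites. Call two bricks linked if their supports intersect. A **cluster** is a finite nonempty set of disjoint bricks of nonzero offset which is connected under this relation. A **polymer** is a dimer or a cluster. Its support is connected, and we say that it meets, or is contained in, a set of sites if its support does.

In a configuration of phase $0$, the classes of linked bricks are finite. We call them the polymers of the configuration. Their supports are disjoint. Conversely, any family of polymers with disjoint supports forms a configuration.

**Small and large clusters:** A **hole** of a cluster is a cell of its support that its bricks do not cover. The holes of the clusters of a configuration are vacant. A cluster is **small** if its support has diameter at most $D$ and it has fewer than $N$ holes. Otherwise it is **large**.

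**Measures:** Let $V$ and $K$ be sets of sites, with $V$ finite. Consider the families of polymers with disjoint supports contained in $V$ in which no large cluster meets $K$. Let $\nu_{V,K}$ be the probability measure on these families proportional to $\lambda^{\text{number of bricks}}$. Write $\nu_V:=\nu_{V,V}$ for the measure with no large clusters.

We use three Markov properties. In (M2) and (M3), $V'$ is $V$ with the supports of the revealed polymers removed.

- **(M1)** Let $\mu$ be a Gibbs measure of phase $0$ and $\Lambda$ a finite set of sites. Given the polymers not contained in $\Lambda$, the rest have law $\nu_{V,\emptyset}$, where $V$ is $\Lambda$ with the revealed supports removed.
- **(M2)** Under $\nu_{V,K}$, given the large clusters meeting a set $A$, the rest have law $\nu_{V',K\cup A}$.
- **(M3)** Under $\nu_{V,K}$, given all polymers meeting $A$, the rest have law $\nu_{V'\setminus A,K}$.

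The last two follow from the product form of the weights. For (M1), the configurations with the given outer polymers are exactly those obtained by adding an arbitrary packing of the cells of $V$. So (M1) is the Gibbs property for these cells.

### 5.2 Small clusters

**Lemma 5.1.** *For all $V$, $K$ and every site $x$,*
$$\nu_{V,K}(\text{a small cluster meets }x)\le(\log\lambda)^C\lambda^{-1}.$$

*Proof.* Let $\omega$ be a family in which a small cluster $\gamma$ meets $x$. Replace each brick $B_{e,z}$ of $\gamma$ by the dimer on the sites $e\times\{\lfloor z/k\rfloor\}$. These dimers lie in the support of $\gamma$. They are disjoint, because the bottoms of two bricks that share a column differ by at least $k$.

Next choose, by a fixed rule, a brick $B_{e,z}\in\gamma$ with $z$ maximal, and add the dimer on $e\times\{\lfloor z/k\rfloor+1\}$. It lies in the support of $\gamma$ because $k\nmid z$, and it lies higher than all the other new dimers. The resulting family $\omega'$ is admissible, and its weight is $\lambda$ times that of $\omega$.

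It remains to bound the number of $\omega$ with a given image $\omega'$. The cells covered by $\gamma$ split into maximal vertical runs. A run begins at a height not divisible by $k$, so the cell just below it is a hole. Hence there are fewer than $N$ runs, all within $D$ sites of $x$. The covered set can therefore be chosen in at most $(k(2D+1)^3)^{2N}\le(\log\lambda)^C$ ways.

The covered set determines the cells $(u,z)$ at which the bricks of $\gamma$ begin. The base of the brick beginning at $(u,z)$ is that of the dimer of $\omega'$ covering the site $(u,\lfloor z/k\rfloor)$. This recovers $\gamma$, and hence $\omega$. ∎

### 5.3 Large clusters

Call a block **defective** if it meets a $*$-connected set of $N$ bad segments, or if it meets a cube of $(D+1)^3$ sites containing at least $N$ vacant cells. Let $U(\sigma)$ be the set of defective blocks.

**Lemma 5.2.** *Under a periodic Gibbs measure of phase $0$, the set $U(\sigma)$ is $\lambda^{-2}$-rare. Almost surely, no large cluster meets a block of $I(U(\sigma))$.*

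*Proof.* A defect of the first kind is witnessed by $N$ bad segments, and one of the second kind by $N$ vacant cells. In both cases the witness lies within $D$ sites of the block. For one block, the number of possible witnesses times the bound from Proposition 4.1 or 3.1 is at most
$$R^3(26e)^N\lambda^{-N/(7k)}\le\lambda^{-36}\qquad\text{or}\qquad(R+D)^3\big(k(D+1)^3\big)^Nv^N\le\lambda^{-36},$$
respectively.

Any finite set of blocks has a subset, of at least an eighth of its size, whose members are at mutual distance at least $2$. Since $2D<R$, witnesses for these blocks are disjoint, and the bounds multiply. So the defects of each kind are $\lambda^{-36/8}$-rare. Lemma 2.1 gives the first claim, as $2\lambda^{-36/16}\le\lambda^{-2}$.

Let $\gamma$ be a large cluster meeting a block $Q$. The segments meeting $\gamma$ form a connected set. By Proposition 4.1, this set avoids the infinite component of good segments. By Lemma 2.2 it lies in $\widehat S$ for a $*$-component $S$ of bad segments.

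If $|S|<N$, the support of $\gamma$ has diameter at most $Nm=D$. Being large, $\gamma$ then has at least $N$ holes, and $Q$ is defective.

If $|S|\ge N$, every block meeting $S$ is defective. The segments in the blocks of $I(U(\sigma))$ then form an infinite connected set that avoids $S$, and hence avoids $\widehat S$.

In both cases $Q\notin I(U(\sigma))$. ∎

## 6 Spatial mixing without large clusters

For a set $A$ of sites, let $\|\nu-\nu'\|_A$ denote the total variation distance between the laws, under $\nu$ and $\nu'$, of the family of polymers meeting $A$.

**Proposition 6.1.** *For every finite $V$, every $x\in V$ and every $A$,*
$$\|\nu_V-\nu_{V\setminus x}\|_A\le2\exp\Big(-\frac{\mathrm{dist}(x,A)}{8D\sqrt\lambda}\Big).$$

*Proof.* Fix $A$ and denote the left side by $\delta(V,x)$. Let $\Delta(r)$ be its supremum over all $V$ and all $x\in V$ with $\mathrm{dist}(x,A)\ge r$. The function $\Delta$ is nonincreasing and at most $1$. Let $\kappa$ be $(D+1)^3$ times the bound of Lemma 5.1. For large $\lambda$,
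$$\kappa\le\frac1{8\sqrt\lambda}. \tag{6.1}$$

*One step.* Suppose $\mathrm{dist}(x,A)>D$, and decompose $\nu_V$ according to the polymer that meets $x$. If there is none, the conditional law is $\nu_{V\setminus x}$. If there is one, with support $Y$, then it does not meet $A$, and the other polymers have law $\nu_{V\setminus Y}$. For a cluster, we pass from $V\setminus x$ to $V\setminus Y$ by removing fewer than $(D+1)^3$ sites one at a time, each within distance $D$ of $x$. Writing $q_y$ for the probability of the dimer on $\{x,y\}$, we get
$$\delta(V,x)\le\sum_yq_y\,\delta(V\setminus x,y)+\kappa\,\Delta\big(\mathrm{dist}(x,A)-D\big). \tag{6.2}$$
Here $y$ runs over the at most four horizontal neighbors of $x$ in $V$.

*Two steps.* Let $p$ be the $\nu_V$-probability that no polymer meets $x$. Let $p_y$ be the $\nu_{V\setminus x}$-probability that no polymer meets $y$. Suppose $\mathrm{dist}(x,A)\ge r>2D$. Applying (6.2) to $(V\setminus x,y)$ gives $\delta(V\setminus x,y)\le(1-p_y+\kappa)\Delta(r-2D)$. Hence
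$$\delta(V,x)\le\Big(\sum_yq_y(1-p_y)+2\kappa\Big)\Delta(r-2D). \tag{6.3}$$

Expressing each probability as a ratio of partition functions shows that $q_y=\lambda pp_y$. Put $q:=\sum_yq_y\le1-p$. By the Cauchy–Schwarz inequality,
$$\sum_yq_y(1-p_y)=q-\lambda p\sum_yp_y^2\le q-\frac{q^2}{4\lambda p}.$$
If $q>\frac12$, the right side is at most
$$1-p-\frac1{16\lambda p}\le1-\frac1{2\sqrt\lambda}.$$
If $q\le\frac12$, the last bound holds trivially.

By (6.1) and (6.3), $\Delta(r)\le\big(1-\frac1{4\sqrt\lambda}\big)\Delta(r-2D)$ for $r>2D$. Iterating $\lceil r/(2D)\rceil-1$ times proves the proposition. ∎

**Corollary 6.2.** *Let $Q$ be a block. If $V_1\cap Q^+=V_2\cap Q^+$ and $K\supset Q^+$, then*
$$\|\nu_{V_1,K}-\nu_{V_2,K}\|_Q\le\lambda^{-2}.$$

*Proof.* In each measure, condition on the polymers not contained in $Q^+$. Those that meet $Q^+$ have diameter at most $D$. So all of them stay at least $R-D$ sites away from $Q$. By (M3), the remaining polymers have laws $\nu_{V_1'}$ and $\nu_{V_2'}$, where $V_1',V_2'\subset Q^+$ differ only at sites at least $R-D$ away from $Q$.

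Pass from $V_1'$ to $V_2'$ one site at a time. By Proposition 6.1, the distance between the conditional laws is at most
$$2(3R)^3\exp\Big(-\frac{R-D}{8D\sqrt\lambda}\Big)\le2(3R)^3e^{-c\log^2\lambda}\le\lambda^{-2}.$$
Averaging over the two conditionings completes the proof. ∎

## 7 Uniqueness within a phase and decay of correlations

**Proposition 7.1.** *Let $\mu,\mu'$ be periodic Gibbs measures of phase $0$. Let $\mathcal A$ be a finite set of blocks, and let $\Lambda$ be the union of the blocks within distance $n$ of $\mathcal A$. Let $\Gamma,\Gamma'$ be independent samples, under $\mu$ and $\mu'$, of the polymers not contained in $\Lambda$. If $|f|\le1$ and $f$ is determined by the polymers meeting $\mathcal A$, then*
$$\mathbb E\,\big|\mu(f\mid\Gamma)-\mu'(f\mid\Gamma')\big|\le C|\mathcal A|\,2^{-n}. \tag{7.1}$$

We first deduce the main theorems and then prove the proposition.

### 7.1 Proof of Theorems 1.1 and 1.2

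Letting $n\to\infty$ in (7.1) shows that $\mu(f)=\mu'(f)$ for every local $f$. Together with Corollary 4.2, this shows that there is exactly one periodic Gibbs measure of phase $0$. Call it $\mu_0$. By translation, $\mu_i$ is the only one of phase $i$, and Corollary 4.2 gives Theorem 1.2.

The symmetries in item 1 of Theorem 1.1 preserve the Gibbs property, periodicity and phase $0$. Hence they preserve $\mu_0$.

Now take $\mu=\mu'=\mu_0$. Averaging over $\Gamma'$ in (7.1) gives
$$|\mathrm{Cov}_{\mu_0}(f,g)|\le C|\mathcal A|2^{-n}$$
for every function $g$ of $\Gamma$ with $|g|\le1$. A tail event is a function of $\Gamma$ for every $n$. It is therefore independent of all local functions, so $\mu_0$ is extremal.

For (1.2), let $\mathcal A$ be the set of blocks meeting $A$. If $\mathrm{dist}(A,A')>(n+1)kR$, then $A'$ is disjoint from $\Lambda$, so $g$ is a function of $\Gamma$. Since $kR\le C\sqrt\lambda\log^3\lambda$, (1.2) follows.

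Finally, fix a site $x$.

- By (M1) and Lemma 5.1, a small cluster meets $x$ with probability at most $(\log\lambda)^C/\lambda$.
- By Lemmas 5.2 and 2.2, a large cluster meets $x$ with probability at most $300\lambda^{-2}$.
- By Proposition 3.1, all $k$ cells of $x$ are vacant with probability at most $v^k=\lambda^{-1/2}$.

The first two bounds give the second part of (1.1). If none of the three events occurs, then $x$ is covered by exactly one of four dimers. These are equally likely by symmetry, which gives the first part. ∎

### 7.2 Proof of Proposition 7.1

We complete $\Gamma,\Gamma'$ to configurations $\sigma,\sigma'$ by revealing polymers from the outside in. We may assume that $n\ge5$.

**The coupling:** The procedure maintains sets of sites $V,V',K$ and a growing set of **dirty** blocks, with two properties.

- (a) Given the history, the unrevealed polymers of $\sigma$ have law $\nu_{V,K}$, and those of $\sigma'$ have law $\nu_{V',K}$.
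- (b) Each revealed polymer either occurs in both configurations or is contained in the dirty blocks. The sets $V$ and $V'$ agree outside the dirty blocks.

Initially $K=\emptyset$, and $V,V'$ are given by (M1). The dirty blocks are those outside $\Lambda$ and those meeting a polymer of $\Gamma$ or $\Gamma'$. Some blocks will be declared *sealed*; initially there are none.

As long as there is an unsealed block at distance exactly $2$ from the dirty set, pick the first such block $Q$ in a fixed order. By (b), $V\cap Q^+=V'\cap Q^+$. Then proceed as follows.

1. Reveal the large clusters meeting $Q^+$, independently in the two configurations. Update $V,V',K$ by (M2). If any were found, declare dirty all blocks that they meet, and move on to the next block.
2. If none were found, reveal the polymers meeting $Q$ in the two configurations, using an optimal coupling. Update $V,V'$ by (M3). If the two families are equal, declare $Q$ **sealed**. Otherwise say that $Q$ has **failed**, and declare the blocks of $Q^+$ dirty.

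Both steps preserve (a) and (b). Once picked, a block is either sealed or within distance $1$ of the dirty set. So each block is picked at most once, and the procedure stops.

At that time every block at distance $2$ from the dirty set is sealed, and its sites have been removed from $V$ and $V'$. Let $W$ be the union of the blocks at distance at least $3$ from the dirty set. Supports are connected, so an unrevealed polymer is either contained in $W$ or disjoint from it. By (a) and (b), the unrevealed polymers in $W$ have the same law $\nu_{V\cap W,K}$ in both configurations, and are independent of the others. Sample them identically, and sample the others independently.

Given $(\Gamma,\Gamma')$, the resulting configurations have laws $\mu(\cdot\mid\Gamma)$ and $\mu'(\cdot\mid\Gamma')$. They have the same polymers meeting $W$. Hence the left side of (7.1) is at most
$$2\,\mathbb P(\text{some dirty block is within distance }2\text{ of }\mathcal A). \tag{7.2}$$

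**A rare set:** By Corollary 6.2, a picked block fails with conditional probability at most $\lambda^{-2}$, whatever the history. Since no block is picked twice, the set $F$ of failed blocks is $\lambda^{-2}$-rare. By Lemma 5.2 the same holds for $U(\sigma)$ and $U(\sigma')$. This uses only the marginal laws of $\sigma$ and $\sigma'$.

Let $U^*$ be the set of blocks within distance $2$ of $F\cup U(\sigma)\cup U(\sigma')$. It is a union of $375$ sets that are $\lambda^{-2}$-rare. By Lemma 2.1 it is $\frac1{600}$-rare for large $\lambda$.

Let $Q$ be a dirty block within distance $n-1$ of $\mathcal A$. We claim that
$$\text{no block of }Q^+\text{ belongs to }I(U^*). \tag{7.3}$$
Since $D<R$, no dimer or small cluster of $\Gamma$ or $\Gamma'$ reaches $Q$. So either $Q$ is within distance $1$ of a failed block, or it meets a large cluster, say of $\sigma$. In the first case $Q^+\subset U^*$. In the second, suppose that a block $Q_1$ of $Q^+$ lies in $I(U^*)$. Then $Q_1^+$ contains no block of $U(\sigma)$, so $Q\in I(U(\sigma))$. This contradicts Lemma 5.2 and proves (7.3).

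**The Peierls bound:** By construction, every dirty block is joined to a block outside $\Lambda$ by a chain of dirty blocks with steps of length at most $3$. Suppose such a chain starts within distance $2$ of some $Q_0\in\mathcal A$. Stop it just before it first reaches distance at least $n$ from $Q_0$. Its last block is then at distance at least $n-3$ from $Q_0$.

Fill in the steps with blocks adjacent to the chain. By (7.3), this gives a $*$-connected set outside $I(U^*)$, of diameter at least $n-5$, containing one of the $125$ blocks within distance $2$ of $Q_0$. By Lemma 2.2, this has probability at most $125\cdot2^{-(n-4)}$. Summing over $Q_0\in\mathcal A$ and using (7.2) proves (7.1). ∎

## 8 Plates with three orientations

In this section $k=2$, flats are allowed, and we prove Theorem 1.3. The word "brick" still means an upright plate, and seams are defined as before. A packing has weight $v^{\#\text{vacant cells}}s^{\#\text{flats}}$, where $v=\lambda^{-1/4}$.

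Call a cell **loose** if it is vacant or covered by a flat, and put $w:=v+4s^{1/4}$. A loose cell is either vacant or one of the four corners of a flat. So the ways of filling a given set of $n$ cells with vacancies and flats have total weight at most $w^n$.

**Lemma 8.1.** *Let $\lambda<\infty$, let $w\le0.002$, and let $M$ be any positive even integer. Under every periodic Gibbs measure, the vacant cells are $v$-rare, the loose cells are $w$-rare, and the seams parallel to a given axis are $e^{-0.02M}$-rare.*

*Proof.* Work on the torus $(\mathbb Z/L\mathbb Z)^3$, with $2M\mid L$. View cells as unit cubes. The center of a plate is then the midpoint of an edge of these cubes, and it determines the plate. The weight is a product over cubes of a reflection-invariant function of the twelve variables on their edges. As in Lemma 3.2, we obtain reflection positivity, now in all three directions. We apply the chessboard estimate with a cell or a segment as the basic box. As in (3.3), the partition function is at least $e^{0.145L^3}$ for large $L$.

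The events that all cells are vacant, or that all are loose, have weights at most $v^{L^3}$ and $w^{L^3}$. This gives the first two claims on the torus.

Reflecting a seam to all $L^3/M$ segments confines every base to the ladders. Given the loose cells, the cutting of each column into pieces is determined, except that a column with no loose cell has two cuttings. By (3.4), this event has weight at most
$$(1+w)^{L^3}\,2^{L^2}\,2^{L^2}\,\varphi^{L^3/4}\le e^{0.125L^3}$$
for large $L$. Its probability is thus at most $e^{-0.02L^3}$, which gives the third claim on the torus.

The proof of Lemma 3.4 applies to this torus and to plates of all three orientations, since again only $O(L^2)$ possible plates lie near the boundary of $\Lambda_L$. This transfers the bounds to periodic Gibbs measures. ∎

From now on, replace "vacant" by "loose" in the definitions of bad segments and defective blocks. By Lemmas 8.1 and 2.1, the bad segments are $\varepsilon$-rare with
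$$\varepsilon=3\max\{Mw,\,e^{-0.02M}\}^{1/3}. \tag{8.1}$$
A good segment is covered by bricks alone. So when $\varepsilon\le1/600$, the conclusions of Proposition 4.1 and Corollary 4.2 concerning offsets and phases hold with the same proofs.

*Proof of item 1 of Theorem 1.3.* Choose a constant $M$, and then $s_0$ and $\lambda_0$, so that $w\le0.002$ and $300\varepsilon\le1/10$. For finite $\lambda$, take a periodic Gibbs measure of phase $0$. By Lemma 2.2, each segment belongs to the infinite component of good segments with probability at least $9/10$. It is then covered by bricks of offset $0$.

For $\lambda=\infty$, take a weak limit point of these measures as $\lambda\to\infty$ with $s$ fixed. The bound $9/10$ persists, and by Lemma 8.1 the limit has no vacancies. For any boundary condition that admits a full packing of positive weight, the conditional laws converge to those of the fully packed model. Almost every boundary condition under the limit is of this kind, so the limit is a Gibbs measure for that model. ∎

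*Proof of item 2 of Theorem 1.3.* Now $w\le5\lambda^{-1/12}$. Take $m$ and $M$ as in Section 2, so that $\varepsilon\le\lambda^{-1/40}$ in (8.1). Take $N=1600$, and define $D$ and $R$ as before.

Allow clusters to contain flats as well as bricks of offset $1$, and give each flat the factor $s\lambda$ in $\nu_{V,K}$. A hole is still a cell of the support not covered by the cluster's *bricks*, so holes are loose. Properties (M1)–(M3) are unchanged. So is the proof of Lemma 5.2, because $\varepsilon^N\le\lambda^{-40}$ and $w^N\le\lambda^{-130}$.

We claim that Lemma 5.1 holds with the bound $(\log\lambda)^C\lambda^{-2/3}$. Clusters without flats are treated as before. Otherwise, suppose that $\gamma$ has $a$ flats occupying upper cells of sites and $b$ flats occupying lower cells, with $a+b\ge1$. Assume $a\ge b$; if not, use the mirror image of the following operation.

Lower each brick to a dimer, as in Lemma 5.1. Replace each of the $a$ upper flats by two dimers on its four sites, and delete the $b$ lower flats. Each new dimer occupies sites whose upper cells belonged to the plate it came from, so the new dimers are disjoint. The weight is multiplied by
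$$\frac{\lambda^{2a}}{(s\lambda)^{a+b}}=\lambda^{a-b}s^{-(a+b)}\ge\min\{\lambda,s^{-2}\}\ge\lambda^{2/3}.$$
To invert the operation, we specify the runs of cells covered by bricks, as before, and the positions of the fewer than $N$ flats. This gives at most $(\log\lambda)^C$ preimages and proves the claim.

The new bound still implies (6.1). Sections 6 and 7 use only this bound, (M1)–(M3), Corollary 4.2, Lemma 5.2 and the $v$-rarity of vacant cells. They therefore apply without change. ∎

# Part III. Concluding remarks

## 9 Discussion and open questions

**Spontaneous choice of the axis:** In our models the layering axis is prescribed. The simulations of [M+] indicate that plates with equal fugacities choose an axis spontaneously at intermediate densities. Our estimates do not reach that regime. One may also ask whether $1\times2\times k$ bricks with all six orientations form layers when $k$ and $\lambda$ are large.

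**The layers at and near full packing:** For fixed small $s>0$ and large $\lambda$, Theorem 1.3 gives layering but does not describe correlations inside a layer. In particular, the power laws reported in [R+] at $\lambda=\infty$ remain unproved.

**Correlation length:** The scale $\sqrt\lambda\log^3\lambda$ in (1.2) comes from a bound valid in every domain, including one-dimensional corridors. We do not expect it to be sharp, especially in the vertical direction.

**Non-periodic Gibbs measures:** Theorem 1.2 leaves open whether a rigid interface between two offsets can exist.
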